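\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\renewcommand{\vec}{\mathbf}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\OO}{\mathrm O}

\title{On the Pointwise Asymptotics of Orthogonal Polynomials\\ on Multiple Intervals with Varying Measurable Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the polynomials orthogonal with respect to $\ee^{-nV}\mu$, where $V$ is a polynomial and $\mu$ is a measure on finitely many intervals that satisfies only Szeg\H{o}'s condition. We prove Plancherel--Rotach asymptotics in the bulk, up to a phase, outside a null set that does not depend on $V$. The main step is a nonlinear version of the polynomial Carleson theorem. It also shows that the solution of the defocusing oscillatory Riemann--Hilbert problem with measurable data is bounded at almost every point of the contour, uniformly over all polynomial phases of a given degree.
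\end{abstract}

\section{Introduction}

Let $\Sigma\subset\mathbb R$ be a finite union of disjoint compact intervals and let
\[
 \mu(\mathrm dx)=\rho(x)\dd x+\mu_{\rm s}(\mathrm dx)
\]
be a finite positive measure on $\Sigma$ with singular part $\mu_{\rm s}$. For a real polynomial $V$, let $p_k=p_k(\cdot\,;n,V)$ be the orthonormal polynomials of $\ee^{-nV}\mu$, so that
\[
 xp_k=b_kp_{k+1}+a_kp_k+b_{k-1}p_{k-1}.
\]
We ask for the behavior of $p_{n+k}(x)$ as $n\to\infty$ at an individual point $x$ of the support, when $\rho$ is not assumed to be continuous anywhere.

These polynomials give the correlation kernels of unitary ensembles, and varying $V$ runs the Toda hierarchy. Their pointwise asymptotics were found for analytic data by Deift, Kriecherbauer, McLaughlin, Venakides and Zhou \cite{DKMVZ}, using the Riemann--Hilbert (RH) problem of Fokas, Its and Kitaev \cite{FIK}. McLaughlin and Miller \cite{MM} replaced analyticity with finite smoothness. For a fixed weight, their $\overline\partial$ method was developed by Yattselev \cite{Yat} and then by Trogdon \cite{Tro}, who treats multiple intervals and differentiable perturbations of Jacobi-like weights. Trogdon's paper is our starting point. Under Szeg\H{o}'s condition alone, asymptotics for varying weights on an interval are known away from the support, see Totik \cite{Tot} and Denisov and Yattselev \cite{DY}.

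On the support the problem has a different character. Already for $V=0$, its linearization is Carleson's theorem on Fourier series \cite{Car}. This nonlinear Carleson problem was solved in a model case by Muscalu, Tao and Thiele \cite{MTT}. Bessonov and Denisov \cite{BD} reformulated it in terms of Schur functions, and Poltoratski obtained convergence and maximal results for Dirac systems \cite{Pol1,Pol2}. See \cite{BN} for averaged asymptotics. Denisov \cite{Den1,Den2} showed that the classical formula for the phase of the oscillations can fail in the Szeg\H{o} class, so the phase has to be left free.

These works on the nonlinear Carleson problem concern a single operator. In RH language, the phase in the jump matrix is a multiple of one fixed function, and the solutions are ordered partial products of transfer matrices. With varying weights, every pair $(n,V)$ has its own Jacobi matrix. The phases form a family with several parameters, and the difference of two of them need not be monotone. The linear counterpart is the polynomial Carleson theorem, conjectured by Stein and proved by Lie \cite{Lie}, see also \cite{ZK}. We prove a nonlinear version of that theorem, Theorem~\ref{t:max}, and deduce Theorems~\ref{t:op} and~\ref{t:rh} from it. To our knowledge, these are the first results of this kind for varying weights or for nonlinear phases.

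The overall scheme of the proof, in which an arbitrary phase is replaced on a range of scales by one from a short list, goes back to Carleson \cite{Car}. Controlling Schur functions by an entropy is an idea of \cite{BD}, and a Hilbert space linearization of the nonlinear Fourier transform is also the basis of Suragan's recent work \cite{Sur}. The two main ingredients added here are an almost orthogonality estimate for unordered phases (Lemma~\ref{l:far}) and a counting argument based on the minimum principle (Lemma~\ref{l:cover}). Neither Carleson's theorem nor Lie's is used.

The rest of this section states the results. Section~\ref{s:max} proves the maximal theorem, and Section~\ref{s:app} applies it to the two RH problems. Section~\ref{s:rec} treats the recurrence coefficients and completes the proof of Theorem~\ref{t:op}. Two technical lemmas are proved in appendices.

Throughout, $z=x+\ii y$, bold capitals are matrices, and bold lower-case letters are vectors. The letters $C$ and $c$ denote positive constants that may change between occurrences. We write $\mathcal P_z$ for the Poisson kernel of $\mathbb C^+$, $\mathcal P[f]$ for the Poisson integral, and $RI$ for the interval concentric with $I$ and $R$ times as long.

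\subsection{The asymptotics of the polynomials}

Let $\nu_V=\psi_V(x)\dd x$ minimize $\iint\log|x-t|^{-1}\dd\nu\dd\nu+\int V\dd\nu$ among probability measures on $\Sigma$, and let $S_V$ be its support \cite{ST,DKM}. Set
\[
 \mathfrak g_V(z)=\int\log(z-t)\,\nu_V(\mathrm dt)+\ell_V,\qquad G_V=\Re\mathfrak g_V,
\]
where the real constant $\ell_V$ is such that $G_V\le V/2$ on $\Sigma$ with equality on $S_V$. Let $\Pi$ be the monic polynomial with simple zeros at the endpoints of $\Sigma$. The usual variation along the vector field $\Pi(t)/(z-t)$ gives
\begin{equation}\label{eq:curve}
 (\mathfrak g_V'-V'/2)^2=P_V/\Pi,\qquad \psi_V=\pi^{-1}|P_V/\Pi|^{1/2}\quad\text{on }S_V,
\end{equation}
with a polynomial $P_V$ of degree at most $2\deg V+\deg\Pi$. So $S_V$ is a finite union of intervals, and $S_V^*=\{x\in\Sigma\mid G_V(x)=V(x)/2\}$ differs from it by a finite set. The \emph{bulk} of $V$ is the set of interior points of $S_V$ where $\psi_V>0$.

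Let $\omega_V$ be the harmonic measure of $S_V$ at infinity, with density $\omega_V'$, and put
\[
 \mathcal S(V)=\int\log^+(\omega_V'/\rho)\dd\omega_V.
\]
Szeg\H{o}'s condition on $S_V$ is $\mathcal S(V)<\infty$. It holds for every $V$ if $\log\rho\in L^p(\Sigma)$ for some $p>2$.

\begin{Theorem}\label{t:op}
There is a set $\mathcal N$ of Lebesgue measure zero, depending only on $\mu$, with the following property. Let $V_n\to V$ be real polynomials of bounded degree with $\sup_n\mathcal S(V_n)<\infty$. Take any subsequence along which the recurrence coefficients of $\ee^{-nV_n}\mu$ have limits
\[
 a_{n+k}\to a_k^\circ,\qquad b_{n+k}\to b_k^\circ,\qquad k\in\mathbb Z.
\]
Then all $b_k^\circ$ are positive. The two-sided Jacobi matrix $J^\circ$ with these entries is reflectionless on $S_V$, and its spectrum lies between $S_V$ and $S_V^*$. For every $x\notin\mathcal N$ in the bulk of $V$ there are real numbers $\varphi_n(x)$ such that, along the subsequence and for each fixed $k\in\mathbb Z$,
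\begin{equation}\label{eq:main}
 \sqrt{\pi\rho(x)}\,\ee^{-nV_n(x)/2}\,p_{n+k}(x;n,V_n)=\Im\bigl(\ee^{\ii\varphi_n(x)}f_k(x)\bigr)+o(1).
\end{equation}
Here $f_k(x)$ is the Weyl solution of $J^\circ$ at $+\infty$, taken at $x+\ii0$ and normalized by $b^\circ_{-1}\Im(f_{-1}\overline{f_0})=1$.
\end{Theorem}

The recurrence coefficients are bounded, so every subsequence contains one of this kind. In particular, $\ee^{-nV_n(x)/2}p_n(x)$ is bounded along the full sequence. If $S_V^*=S_V$, then $J^\circ$ lies in the isospectral torus of $S_V$ and $f_k$ is given by Riemann theta functions \cite[Chapters~8 and~9]{Tes}. If $S_V^*=[-1,1]$, no subsequence is needed, and after redefining the phase we obtain, for $x=\cos\vartheta$,
\[
 \sqrt{\rho(x)}\,\ee^{-nV_n(x)/2}p_{n+k}(x)=\sqrt{\frac2{\pi\sin\vartheta}}\,\cos\bigl(k\vartheta+\varphi_n(x)\bigr)+o(1).
\]

\subsection{The oscillatory Riemann--Hilbert problem}

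Let $r\in L^2(\mathbb R)$ with $\|r\|_\infty<1$, and let $\theta$ be a real polynomial. The RH problem
\begin{equation}\label{eq:rh}
 \vec X_\theta^+=\vec X_\theta^-\begin{bmatrix}1-|r|^2&-\bar r\,\ee^{2\ii\theta}\\ r\,\ee^{-2\ii\theta}&1\end{bmatrix}\quad\text{on }\mathbb R,\qquad \vec X_\theta-\vec I\in H^2(\mathbb C^\pm),
\end{equation}
has a unique solution, given by a Neumann series with ratio $\|r\|_\infty$, see \cite{DZ}. It is the inverse scattering problem of the defocusing nonlinear Schr\"odinger hierarchy. The coefficients of $\theta$ are the position and the times, and the columns of $\vec X_\theta$ are normalized Jost solutions. Define
\[
 \mathcal M_Dr(x)=\sup_{\deg\theta\le D}\ \sup_{y>0}\ \bigl(|(\vec X_\theta)_{12}|+|(\vec X_\theta)_{21}|\bigr)(x+\ii y).
\]

\begin{Theorem}\label{t:rh}
For every $D\ge1$ and almost every $x$,
\[
 \sup_{\deg\theta\le D}\ \sup_{y>0}\|\vec X_\theta(x+\ii y)\|<\infty .
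\]
Moreover, with a constant that depends only on $D$,
\[
 |\{\mathcal M_Dr>\lambda\}|\le\frac{C}{\lambda^2}\int_{\mathbb R}\log\frac1{1-|r|^2}\dd x,\qquad 0<\lambda\le1.
\]
\end{Theorem}

Thus, at almost every energy, the Jost solutions are bounded uniformly in space and time. Replacing $(r,\lambda)$ by $(\epsilon r,\epsilon\lambda)$ and letting $\epsilon\to0$ recovers the weak $L^2$ bound for the polynomial Carleson operator.

\section{A maximal theorem for families of phases}\label{s:max}

\subsection{The setting}

For $p$, $q$ in the unit disk let
\[
 d(p,q)=\operatorname{artanh}\left|\frac{p-q}{1-p\bar q}\right|,\qquad
 \delta(p,q)=\log\frac{|1-p\bar q|^2}{(1-|p|^2)(1-|q|^2)}=2\log\cosh d(p,q).
\]
Oscillations are measured in the hyperbolic metric $d$. A matrix $\vec T$ acts by $p\mapsto(T_{21}+T_{22}p)/(T_{11}+T_{12}p)$, and $\boldsymbol\sigma_1$, $\boldsymbol\sigma_3$ are the Pauli matrices.

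Let $\Omega=\{|z|<8\}$ and $\Omega^+=\Omega\cap\mathbb C^+$. We are given an integer $D\ge1$, a nonnegative harmonic function $K$ in $\mathbb C^+$, and analytic vectors $\vec u^\pm$ in $\Omega^+$. For each $\alpha$ in a countable set we are given a \emph{phase} $\theta_\alpha$, analytic in $\Omega$ and real on the axis, and a matrix $\vec M_\alpha$, analytic in $\Omega$, with
\[
 \det\vec M_\alpha=1,\qquad \vec M_\alpha(\bar z)=\boldsymbol\sigma_1\overline{\vec M_\alpha(z)}\boldsymbol\sigma_1 .
\]
So $\vec M_\alpha\in\mathrm{SU}(1,1)$ on the axis. We assume the following.
\begin{enumerate}
\item[(H1)] In $\Omega^+$, $\vec M_\alpha\vec u^+=\ee^{\ii\theta_\alpha}A_\alpha\,(1,F_\alpha)^{\mathsf T}$ with $A_\alpha\ne0$, and $\vec M_\alpha\vec u^-$ is a nonzero multiple of $(B_\alpha,1)^{\mathsf T}$. Here $|F_\alpha|<1$ and $|B_\alpha|<1$.
\item[(H2)] In $\Omega^+$, $\delta(F_\alpha,\overline{B_\alpha})\le K$ and $\bigl|\log\bigl(|A_\alpha|^2(1-|F_\alpha|^2)\bigr)\bigr|\le K$.
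\item[(H3)] For all $\alpha$, $\beta$ there is a polynomial $P$ of degree at most $D$ with $|P|\le|\theta_\alpha'-\theta_\beta'|\le D|P|$ in $\Omega$.
\end{enumerate}
Fix $s_*\ge1$ and $0<s\le s_*$. In this section constants depend only on $D$ and $s_*$. Put
\[
 \mathcal G_s=\{\xi\in[0,1)\mid K(\xi+\ii y)\le s^2\text{ for }0<y\le1\}.
\]
Our goal is to bound the oscillation of all the $F_\alpha$ on the vertical line above most points of $\mathcal G_s$. Until Theorem~\ref{t:max} the index set is finite.

Multiplying $\vec M_\alpha$ on the left by a constant element of $\mathrm{SU}(1,1)$ preserves the hypotheses and moves $F_\alpha$ and $\overline{B_\alpha}$ by the same isometry. We call this a change of \emph{gauge}, and say that $\alpha$ is \emph{centered} at $z_0$ if $F_\alpha(z_0)=0$. The function
\[
 \tau_\alpha=d(F_\alpha,\overline{B_\alpha})
\]
does not depend on the gauge, and $\tanh^2\tau_\alpha\le K$. The function $H_\alpha=\log|A_\alpha|^2+K$ is harmonic, and by (H2),
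\begin{equation}\label{eq:H}
 2d(F_\alpha,0)-2\le\log\frac1{1-|F_\alpha|^2}\le H_\alpha\le2K+2d(F_\alpha,0).
\end{equation}

On $|z|\le6$, a positive harmonic function $H$ in $\Omega^+$ is comparable to a positive harmonic function in $\mathbb C^+$, as one sees by comparing Poisson kernels. So the weak type bound for the nontangential maximal function \cite{Gar} applies to it. Also, for $z_0=x_0+\ii y_0$ with $|z_0|\le3$ and $0<y_0\le1$,
\begin{equation}\label{eq:harnack}
 H(z)\le C\frac{|z-\bar z_0|^2}{yy_0}H(z_0),\qquad
 \int_{-5}^5H(x+\ii y)\mathcal P_{z_0}(x)\dd x\le CH(z_0),
\end{equation}
the first for $|z|\le6$ and the second for $0\le y\le2y_0$.

\begin{Lemma}\label{l:lip}
Let $|z_0|\le6$. If $\tanh\tau_\alpha\le\sigma$ for $|z-z_0|\le y_0/4$, then
\[
 \frac{|F_\alpha'(z_0)|}{1-|F_\alpha(z_0)|^2}+\frac{|B_\alpha'(z_0)|}{1-|B_\alpha(z_0)|^2}\le\frac{C\sigma}{y_0}.
\]
In particular, the left side is always at most $C\sqrt{K(z_0)}/y_0$.
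\end{Lemma}

\begin{proof}
In every gauge, $F_\alpha-\overline{B_\alpha}$ is harmonic and bounded by $2\sigma$ in the disk. So $|F_\alpha'(z_0)|+|B_\alpha'(z_0)|\le C\sigma/y_0$. Choose the gauge first with $F_\alpha(z_0)=0$ and then with $B_\alpha(z_0)=0$.
\end{proof}

\subsection{Comparing two phases}

For two indices set
\[
 \Delta=\theta_\alpha-\theta_\beta,\qquad \vec T=\vec M_\alpha\vec M_\beta^{-1},\qquad \chi=\ee^{\ii\Delta}A_\alpha/A_\beta,\qquad H=1+H_\alpha+H_\beta .
\]
Note that $|\chi|^2=\exp(H_\alpha-H_\beta-2\Im\Delta)$. For an interval $I$ let $\|\Delta\|_I=|I|\sup_I|\Delta'|$. By (H3), for $I\subset I'\subset[-6,6]$,
\begin{equation}\label{eq:doubling}
 \frac{|I'|}{|I|}\|\Delta\|_I\le\|\Delta\|_{I'}\le C\Bigl(\frac{|I'|}{|I|}\Bigr)^{D+1}\|\Delta\|_I .
\end{equation}
By (H1) and $\det\vec T=1$, we have in $\Omega^+$
\begin{equation}\label{eq:T}
 \vec T=\begin{bmatrix}1&B_\alpha\\F_\alpha&1\end{bmatrix}
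 \begin{bmatrix}\chi&0\\0&\tilde\chi\end{bmatrix}
 \begin{bmatrix}1&B_\beta\\F_\beta&1\end{bmatrix}^{-1},\qquad
 \chi\tilde\chi=\frac{1-F_\beta B_\beta}{1-F_\alpha B_\alpha}.
\end{equation}
This gives the two identities
\begin{equation}\label{eq:Z}
 T_{22}-F_\alpha T_{12}=\frac1\chi,\qquad
 Z:=\chi T_{22}=\frac1{1-F_\alpha B_\alpha}-\frac{\chi^2F_\alpha B_\beta}{1-F_\beta B_\beta}.
\end{equation}

For an ordered product of transfer matrices, $1/T_{22}$ is a bounded analytic function in a half-plane. The next proof recovers this property in thin rectangles, away from the stationary points of $\Delta$.

\begin{Lemma}[separated phases]\label{l:far}
Let $|z_0|\le3$, $0<y_0\le1$ and $K(z_0)\le Cs^2$. Let $\alpha$ be centered at $z_0$ and let $\beta$ be in any gauge. If $\Lambda=\|\Delta\|_{[x_0-y_0,x_0+y_0]}$, then
\[
 \left|\int_{-4}^4T_{22}(x)^{-2}\,\mathcal P_{z_0}(x)\dd x\right|\le C\Lambda^{-\gamma},\qquad \gamma=\frac1{100(D+1)}.
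\]
\end{Lemma}

\begin{proof}
On the axis $|T_{22}|^2=1+|T_{12}|^2\ge1$, so we may assume that $\Lambda$ is large. Put $\epsilon=\Lambda^{-\gamma}$ and $d_0=d(F_\beta(z_0),0)$.

Suppose first that $d_0\ge1/\epsilon$. Let $\tilde H_\beta$ denote $H_\beta$ in the gauge centered at $z_0$. By \eqref{eq:H} and the triangle inequality, $H_\beta\ge2d_0-\tilde H_\beta-4$. The first identity in \eqref{eq:Z} then gives, almost everywhere on the axis,
\[
 |T_{22}|^{-2}\le4|\chi|^2\le C\exp(H_\alpha+\tilde H_\beta-2d_0).
\]
By \eqref{eq:harnack}, $H_\alpha+\tilde H_\beta\le d_0$ outside a set of $\mathcal P_{z_0}$-measure $C/d_0$. So the integral is $\OO(\epsilon)$.

Now suppose that $d_0\le1/\epsilon$, so that $H(z_0)\le C/\epsilon$. This bound, which is symmetric in $\alpha$ and $\beta$, is all that we use about the gauges from here on. Change variables affinely so that $z_0=\ii$. Let $X$ be the part of the interval of integration that lies in $[-1/\epsilon,1/\epsilon]$. It contains $[-1,1]$, and the rest contributes $\OO(\epsilon)$.

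By (H3), $|\Delta''|\le C\Lambda\epsilon^{-D}$ within distance $1$ of $X$. By the Remez inequality, $|\Delta'|\ge\Lambda\epsilon^{2D}$ on $X$ outside a set of length $C\epsilon$. Cut $X$ into equal intervals $J$ of length $\ell\asymp\epsilon^{3D+1}$. Those contained in the exceptional set contribute $\OO(\epsilon)$ in total. For each of the others, $\pm\Re\Delta'\ge\Lambda\epsilon^{2D}/2$ within distance $4\ell$ of $J$, with a fixed sign. Interchanging $\alpha$ and $\beta$ conjugates $T_{22}$ on the axis, so we may take the upper sign.

Put $\eta=\Lambda^{-1/4}$. In the rectangle $5J\times(0,\eta]$ we have $\Im\Delta\ge\Lambda\epsilon^{2D}y/2$. By \eqref{eq:harnack}, both $yH$ and $\int_{5J}H(x+\ii y)\dd x$ are at most $C\epsilon^{-3}$ there. Hence
\begin{equation}\label{eq:thin}
 \iint_{5J\times(0,\eta)}H^{3/2}\le C\epsilon^{-9/2}\eta^{1/2}=o(\ell^2),\qquad
 H-2\Im\Delta\le-\Lambda^{1/2}\quad\text{for }y=\eta .
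\end{equation}
Since $\Re(1-F_\alpha B_\alpha)^{-1}>1/2$ and $|1-F_\beta B_\beta|^{-1}\le2\ee^{H_\beta}$, the second identity in \eqref{eq:Z} gives
\[
 \Re Z\ge\tfrac12-2\ee^{H-2\Im\Delta}.
\]
In some neighborhood of $5J$ we have $|T_{12}/T_{22}|<1$. There the first identity gives $1/Z=1-F_\alpha T_{12}/T_{22}$, and so $\Re Z>1/2$.

Thus $v=8(\frac14-\Re Z)^+$ vanishes near the bottom and the top of the rectangle, and $v\le16\ee^H$. Extended by zero, it is subharmonic in the strip over $5J$. By \eqref{eq:thin} and Lemma~\ref{l:domar}, $v<1$ over $3J$. That is, $\Re Z>1/8$ in $3J\times(0,\eta]$.

So $1/T_{22}=\chi/Z$ is analytic in this smaller rectangle, and its modulus is at most $8\exp(H/2-\Im\Delta)$. It is at most $1$ on the bottom and at most $8\exp(-\Lambda^{1/2}/2)$ on the top. A second use of Lemma~\ref{l:domar}, for $(|T_{22}|^{-1}-2)^+$, gives $|T_{22}|^{-1}\le3$ in $J\times[0,\eta]$. By Cauchy's theorem,
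\[
 \int_JT_{22}(x)^{-2}\frac{\mathrm dx}{1+x^2}=\OO(\eta).
\]
There are at most $2/(\epsilon\ell)$ intervals $J$, and $\eta/(\epsilon\ell)=\OO(\epsilon)$.
\end{proof}

\begin{Lemma}[close phases]\label{l:near}
Let $\xi\in\mathcal G_s$, and let $I\ni\xi$ be an interval of length $y_1\le1$ with $\|\Delta\|_I\le1$. For $0<t\le1$ put $z=\xi+\ii ty_1$ and $d_1=d(F_\beta(z),F_\beta(\xi+\ii y_1))$. If $t^{1/2}\ee^{2d_1}\le c$, then
\[
 d\bigl(F_\alpha(z),\vec T(\xi)F_\beta(z)\bigr)\le Cs\,t^{1/2}\ee^{2d_1}.
\]
\end{Lemma}

\begin{proof}
The statement does not depend on the gauges, so center both indices at $\xi+\ii y_1$. In the upper half-disk of radius $2y_1$ about $\xi$ we have $|\Im\Delta|\le C$ and $K\le Cs^2y_1/y$. Integrating Lemma~\ref{l:lip} shows that $F_\alpha$, $B_\alpha$, $F_\beta$, $B_\beta$ are $\OO(s\sqrt{y_1/y})$ there.

By \eqref{eq:H} and \eqref{eq:T}, the diagonal entries of $\vec T$ are $\OO(\ee^{CH})$ and the off-diagonal entries are $\OO(s\sqrt{y_1/y}\,\ee^{CH})$. Symmetry gives the reflected bounds in the lower half-disk. The mean of $H$ over the half-disk is bounded, by \eqref{eq:harnack}. Since $\log|T_{ij}|$ is subharmonic, the diagonal entries are $\OO(1)$ and the others are $\OO(s)$ within distance $3y_1/2$ of $\xi$.

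By the Schwarz lemma, $\vec T(\xi)^{-1}\vec T(z)$ has diagonal entries $1+\OO(t)$ and off-diagonal entries $\OO(st)$. It therefore moves $F_\beta(z)$ by a Euclidean distance of at most $Ct(s+|F_\beta(z)|)\le Cst^{1/2}$. The claim follows from $F_\alpha(z)=\vec T(z)F_\beta(z)$ and $1-|F_\beta(z)|\ge\ee^{-2d_1}$.
\end{proof}

\subsection{Covering the large tiles}

For a dyadic interval $I\subset[0,1)$ with $|I|\le1/2$, let $W_I=\bar I\times[|I|/2,|I|]$. Let $z_I$ be the midpoint of its top edge and $W_I^*$ its closed $|I|/4$-neighborhood. Call $I$ \emph{admissible} if it meets $\mathcal G_s$. In that case $K\le Cs^2$ and $\tau_\alpha\le Cs$ on $W_I^*$, by Harnack's inequality.

A \emph{tile} is a pair $(I,\alpha)$ with $I$ admissible. Put $\sigma_k=2^{-k}s$, and let $\kappa\le1/(2s_*)$ be a small constant, fixed in the next proof. A tile is \emph{$k$-large} if $|I|\le\kappa\sigma_k$ and $\tau_\alpha\ge\sigma_k$ at some point of $W_I^*$.

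\begin{Lemma}\label{l:cover}
For each $k\ge1$ there are numbers $2\le R_k,L_k\le C2^{Ck}$ and a family of $k$-large tiles $(I_j,\alpha_j)$ with
\[
 \sum_j|I_j|\le Ck4^kK(\ii)/s^2,
\]
such that every $k$-large tile $(I,\alpha)$ satisfies, for some $j$,
\begin{equation}\label{eq:cover}
 |I|\le|I_j|,\qquad I\subset R_kI_j,\qquad \|\theta_\alpha-\theta_{\alpha_j}\|_I\le L_k .
\end{equation}
\end{Lemma}

Any tile that satisfies \eqref{eq:cover} for some $j$ is said to be \emph{covered at level $k$}.

\begin{proof}
Write $\sigma=\sigma_k$. Go through the $k$-large tiles in order of decreasing length, and select each one that is not covered by an earlier selection. It remains to choose $R_k$ and $L_k$ so that the sum is bounded. We may restrict attention to finitely many of the selected tiles.

\emph{A linearization.} Let $\mathcal D$ be the Dirichlet space of analytic functions in the unit disk, modulo constants, with the conformally invariant norm $\|g\|^2=\pi^{-1}\iint|g'|^2$. Its reproducing kernel is $-\log(1-p\bar q)$, so the functional $g\mapsto g(p)-g(q)$ has squared norm $\delta(p,q)$.

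Fix a reference index $o$. For almost every $x\in[-4,4]$, the boundary values $F_o(x)$ and $B_o(x)$ lie in the open disk, by \eqref{eq:H} and (H2). Let $\Xi(x)\in\mathcal D$ represent the functional $g\mapsto g(F_o(x))-g(\overline{B_o(x)})$. For $\alpha$ in any gauge, let $N_\alpha(x)\in\mathcal D$ be the automorphism of the disk given by $\vec M_\alpha(x)\vec M_o(x)^{-1}$. Then
\begin{equation}\label{eq:gram}
 \|\Xi\|^2\le K,\qquad \|N_\alpha\|=1,\qquad \langle N_\alpha,\Xi\rangle=F_\alpha-\overline{B_\alpha},\qquad
 \langle N_\alpha,N_\beta\rangle=\overline{T_{22}}^{\,-2}.
\end{equation}
The last identity holds because, by invariance, the inner product equals $(N_\alpha\circ N_\beta^{-1})'(0)$. Write $\langle\cdot,\cdot\rangle_z$ and $\|\cdot\|_z$ for the inner product and norm of $L^2([-4,4],\mathcal P_z\dd x;\mathcal D)$.

Fix $\kappa_1>0$ with $\tanh(t/2)\ge4\kappa_1t$ for $0\le t\le s_*$. For a set $\mathcal A$ of selected tiles define
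\[
 K_{\mathcal A}(z)=\inf\Bigl\{\Bigl\|\Xi-\sum t_\nu N_\nu\Bigr\|_z^2+\kappa_1\sigma\sum|t_\nu|\Bigr\}.
\]
The infimum is over finite sums with complex constants $t_\nu$, where each $N_\nu$ is some $N_{\alpha_j}$, $j\in\mathcal A$, in an arbitrary gauge. As an infimum of nonnegative harmonic functions, $K_{\mathcal A}$ is continuous and superharmonic in $\mathbb C^+$. Also $0\le K_{\mathcal A}\le K$.

\emph{A minimum principle.} By Lemma~\ref{l:lip}, there is a closed disk $U_j$ of radius $c2^{-k}|I_j|$, centered in $W_{I_j}^*$, on which $\tau_{\alpha_j}\ge\sigma/2$. Let $e_j$ be the harmonic measure of $U_j$ in $\mathbb C^+\setminus U_j$, extended by $1$ on $U_j$. Comparison with the Green's function gives $e_j(\ii)\ge c|I_j|/k$.

Choose $C_1$ so that $K<C_1s^2/2$ on all $U_j$. Let $w_j$ be $C_1s^2$ times the harmonic measure of $\mathbb R\setminus RI_j$ in $\mathbb C^+$. We take $R=C4^k$ so large that $w_j\le\kappa_1^2\sigma^2/2$ on $U_j$, and we set $R_k=10R$. We claim that, for every $\mathcal A$,
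\[
 \Psi_{\mathcal A}:=K_{\mathcal A}+\sum_{j\in\mathcal A}w_j-\kappa_1^2\sigma^2\sum_{j\notin\mathcal A}e_j\ge0\quad\text{in }\mathbb C^+ .
\]
The lemma follows from $\Psi_\varnothing(\ii)\ge0$.

Suppose the claim is false. The $e_j$ tend to zero on the axis and at infinity, so the negative minimum of $\Psi_{\mathcal A}(z)$ over all pairs $(\mathcal A,z)$ is attained. Since $\Psi_{\mathcal A}$ is superharmonic outside $\bigcup_{j\notin\mathcal A}U_j$, we may take a minimizing pair with $z\in U_j$ for some $j\notin\mathcal A$.

Let $l\in\mathcal A$. If $w_l(z)>K(z)$, then removing $l$ from $\mathcal A$ lowers $\Psi_{\mathcal A}(z)$. So $w_l(z)\le K(z)$, and $z$ lies in the half-disk with diameter $RI_l$. It follows that the later selected of $I_j$, $I_l$ is contained in $R_k$ times the earlier. As it was selected, $\|\theta_{\alpha_j}-\theta_{\alpha_l}\|$ exceeds $L_k$ on the later interval. By \eqref{eq:doubling},
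\[
 \|\theta_{\alpha_j}-\theta_{\alpha_l}\|_{[x-y,x+y]}\ge cL_kR_k^{-D-1}.
\]

Let $N$ be $N_{\alpha_j}$ in the gauge centered at $z$. Let $g=\sum t_\nu N_\nu$ nearly attain $K_{\mathcal A}(z)$, so that $\sum|t_\nu|\le Cs^2/\sigma=C4^k\sigma$. By Lemma~\ref{l:far} and \eqref{eq:gram},
\[
 |\langle N,g\rangle_z|\le C4^k\sigma\bigl(L_kR_k^{-D-1}\bigr)^{-\gamma}\le\kappa_1\sigma
\]
if $L_k=C2^{Ck}$ with $C$ large. The function $F_{\alpha_j}-\overline{B_{\alpha_j}}$ is harmonic and bounded by $2$ in $\Omega^+$. So it differs at $z$ by $\OO(y)$ from the Poisson integral of its values on $[-4,4]$. Since $y\le2\kappa\sigma$, a small choice of $\kappa$ gives
\[
 |\langle N,\Xi\rangle_z|\ge\tanh\tau_{\alpha_j}(z)-Cy\ge3\kappa_1\sigma .
\]
Hence $|\langle N,\Xi-g\rangle_z|\ge2\kappa_1\sigma$. Adding $tN$ to $g$, with $|t|=\kappa_1\sigma$ and a suitable argument, shows that $K_{\mathcal A\cup\{j\}}(z)\le K_{\mathcal A}(z)-2\kappa_1^2\sigma^2$. Therefore
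\[
 \Psi_{\mathcal A\cup\{j\}}(z)-\Psi_{\mathcal A}(z)\le\bigl(-2+\tfrac12+1\bigr)\kappa_1^2\sigma^2<0,
\]
which contradicts minimality.
\end{proof}

\subsection{The oscillation for a single phase}

Given a dyadic interval $I_0$, an index $\alpha$ and $\sigma>0$, the \emph{tree} $\mathcal T(I_0,\alpha,\sigma)$ consists of the admissible $I\subset I_0$ such that $\tau_\alpha\le\sigma$ on $W_{I'}^*$ for all dyadic $I'$ with $I\subset I'\subset I_0$.

\begin{Lemma}\label{l:tree}
For $\lambda\ge1$, the intervals $I\in\mathcal T(I_0,\alpha,\sigma)$ with $d(F_\alpha(z_I),F_\alpha(z_{I_0}))>C\lambda\sigma$ cover a set of measure at most $\ee^{-\lambda}|I_0|$.
\end{Lemma}

\begin{proof}
Drop the index and center at $z_{I_0}$. By Lemma~\ref{l:lip}, $F$ oscillates by at most $C\sigma$ on each box $W_I$ of the tree. Call the maximal intervals of the tree with $d(F(z_I),0)>\lambda_0\sigma$ the stopping intervals. It suffices to find a bounded $\lambda_0$ for which they cover at most half of $I_0$. Indeed, each is the top of a tree of the same kind, and the usual John--Nirenberg iteration applies.

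Let $\lambda_0$ be a large constant and suppose first that $\lambda_0\sigma\le1$. Let $U$ be the union of the boxes $W_I$ over those $I$ in the tree that have length at least $\epsilon$ and lie in no stopping interval. This is the region between the top edge of $W_{I_0}$ and a staircase, and its perimeter is at most $6|I_0|$. On $U$ we have $|F|\le C\lambda_0\sigma$ and $|\overline F-B|\le2\sigma$. Cauchy's theorem for $FB$ gives
\[
 \oint_{\partial U}|F|^2\dd x=\Re\oint_{\partial U}F(\overline F-B)\dd z\le C\lambda_0\sigma^2|I_0| .
\]
On the top edge $|F|\le C\sigma$. The staircase contains the top edge of $W_I$ for each stopping interval with $|I|\ge\epsilon$, and there $|F|\ge\lambda_0\sigma/2$. Letting $\epsilon\to0$, we see that the stopping intervals have total length at most $C|I_0|/\lambda_0\le|I_0|/2$.

In the remaining case $\sigma$ is bounded below. By \eqref{eq:H}, $2d(F,0)\le H_\alpha+2$ and $H_\alpha(z_{I_0})\le C$. The weak type bound for the maximal function of $H_\alpha$ gives the claim with a larger $\lambda_0$.
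\end{proof}

\subsection{The maximal estimate}

We can now combine the four lemmas.

\begin{Theorem}\label{t:max}
Assume \textup{(H1)--(H3)}. For $0<s\le s_*$ and $\lambda\ge1$ we have $|[0,1)\setminus\mathcal G_s|\le CK(\ii)/s^2$ and
\[
 \Bigl|\Bigl\{\xi\in\mathcal G_s\Bigm|\sup_\alpha\ \osc_{0<y\le cs}F_\alpha(\xi+\ii y)>C\lambda s\Bigr\}\Bigr|\le C\ee^{-\lambda}\frac{K(\ii)}{s^2}.
\]
The constants depend only on $D$ and $s_*$.
\end{Theorem}

\begin{proof}
The first bound is the weak type inequality for $K$. For the second, by monotone convergence we may keep the index set finite.

\emph{The exceptional set.} Fix $C_2\ge2$ so that $\tau_\alpha\le C_2\sigma_1$ on $W_I^*$ for every tile. For each $k$ and each tile $(I_j,\alpha_j)$ selected at level $k$, consider the trees $\mathcal T(I_0,\alpha_j,C_2\sigma_k)$, where $I_0$ has length $|I_j|$ and meets $R_kI_j$. There are at most $R_k+2$ of them. Apply Lemma~\ref{l:tree} to each, with $\lambda+C_3k$ in place of $\lambda$. For $C_3$ large, the resulting sets have total measure at most
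\[
 \sum_{k\ge1}C2^{Ck}\ee^{-\lambda-C_3k}K(\ii)/s^2\le C\ee^{-\lambda}K(\ii)/s^2 .
\]
Fix $\xi\in\mathcal G_s$ outside these sets, and fix $\alpha$.

\emph{Sorting the scales.} For $2^{-q}\le\kappa s$, let $I^q$ be the dyadic interval of length $2^{-q}$ containing $\xi$. By \emph{step $q$} we mean the segment from $\xi+\ii2^{-q}$ to $\xi+\ii2^{-q-1}$. Let $k(q)$ be the least $k\ge1$ such that either $2^{-q}>\kappa\sigma_k$ or $(I^q,\alpha)$ is covered at level $k$. If $k(q)\ge2$, then $|I^q|\le\kappa\sigma_{k(q)-1}$ and the tile is not $(k(q)-1)$-large. So in all cases $\tau_\alpha\le C_2\sigma_{k(q)}$ on $W_{I^q}^*$, and
\begin{equation}\label{eq:step}
 F_\alpha\text{ oscillates by at most }C\sigma_{k(q)}\text{ on step }q.
\end{equation}
If $(I^q,\alpha)$ is covered at some level, then so is $(I^{q+1},\alpha)$. Hence $\{q\mid k(q)=k\}$ consists of at most one $q$ with $2^{-q}>\kappa\sigma_k$, together with an interval of integers
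\[
 Q_k=\{q\mid(I^q,\alpha)\text{ is covered at level }k\text{ and at no lower level}\}.
\]
We will show that $F_\alpha$ oscillates by at most $C(\lambda+k)\sigma_k$ on the union of the steps in $Q_k$. Summing over $k$ then proves the theorem.

\emph{Replacing the phase.} Let $q_1=\min Q_k$, and let $(I_j,\beta)$ cover $(I^{q_1},\alpha)$ at level $k$. Put $q_2=q_1+\lceil\log_2L_k\rceil\le q_1+Ck$. By \eqref{eq:doubling}, $\|\theta_\alpha-\theta_\beta\|_{I^q}\le1$ for $q\ge q_2$. Let $I_0\ni\xi$ be the dyadic interval of length $|I_j|$.

We claim that $I^q\in\mathcal T(I_0,\beta,C_2\sigma_k)$ whenever $q\ge q_2$ and $q+1\in Q_k$. For $k=1$ this is the choice of $C_2$. If it failed for some $k\ge2$, then $(I^{q'},\beta)$ would be $(k-1)$-large for some $q'\le q$. It would be covered at level $k-1$ by a tile with some index $\beta'$. Then
\[
 \|\theta_\alpha-\theta_{\beta'}\|_{I^{q+1}}\le1+L_{k-1}/2\le L_{k-1},
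\]
so that tile would also cover $(I^{q+1},\alpha)$. This contradicts $q+1\in Q_k$.

By the choice of $\xi$, $F_\beta$ therefore oscillates by at most $C(\lambda+k)\sigma_k\le C\lambda$ on the union of these steps $q$. Apply Lemma~\ref{l:near} with $y_1=2^{-q_2}$. It shows that on those steps with $q\ge q_2+C(\lambda+k)$, the function $F_\alpha$ stays within distance $\sigma_k$ of the image of $F_\beta$ under the fixed isometry $\vec T(\xi)$. So $F_\alpha$ oscillates by at most $C(\lambda+k)\sigma_k$ on their union. At most $C(\lambda+k)$ steps of $Q_k$ remain, and \eqref{eq:step} applies to them.
\end{proof}

\section{Application to the two Riemann--Hilbert problems}\label{s:app}

\subsection{The oscillatory problem}

\begin{proof}[Proof of Theorem~\ref{t:rh}]
Let $K=\mathcal P[-\log(1-|r|^2)]$ and $\mathcal E=-\int\log(1-|r|^2)\dd x$. We have $\det\vec X_\theta=1$ and $\vec X_\theta(\bar z)=\boldsymbol\sigma_1\overline{\vec X_\theta(z)}\boldsymbol\sigma_1$. The matrix
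\[
 \vec M_\theta=\vec X_\theta\,\ee^{\ii\theta\boldsymbol\sigma_3}\vec X_0^{-1}
\]
has no jump and takes its boundary values locally in $L^1$, so it is entire. Let $\vec u^+$ and $\vec u^-$ be the columns of $\vec X_0$. In terms of the entries $X_{ij}$ of $\vec X_\theta$ in $\mathbb C^+$,
\[
 A_\theta=X_{11},\qquad F_\theta=X_{21}/X_{11},\qquad B_\theta=X_{12}/X_{22}.
\]
The jump condition and the symmetry give, on the axis,
\[
 |X_{11}|^2-|X_{21}|^2=1-|r|^2,\qquad |X_{22}|^2-|X_{12}|^2=1 .
\]

Suppose first that $r\in C_c^\infty$. Then $\vec X_\theta$ is continuous up to the axis and tends to $\vec I$ at infinity. The argument principle along the homotopy $tr$, $0\le t\le1$, shows that $X_{11}$ and $X_{22}$ have no zeros. So $|F_\theta|,|B_\theta|<1$. The functions
\[
 E^+=\log(|X_{11}|^2-|X_{21}|^2),\qquad E^-=\log(|X_{22}|^2-|X_{12}|^2)
\]
are superharmonic, so $E^+\ge-K$ and $E^-\ge0$. From $\det\vec X_\theta=1$ we get $E^++E^-+\delta(F_\theta,\overline{B_\theta})=0$. Therefore
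\[
 -K\le E^+\le0\le E^-\le K,\qquad \delta(F_\theta,\overline{B_\theta})\le K .
\]
For general $r$, approximate in $L^2$ without increasing $\|r\|_\infty$. The Neumann series shows that $\vec X_\theta(z)$ converges for $y>0$, so these inequalities persist. Thus (H1) and (H2) hold, and (H3) is clear.

Take finitely many phases, and apply Theorem~\ref{t:max} to $[0,R)$ and $[-R,0)$ after an affine change of variable. We have $RK(x+\ii R)\le\mathcal E$, and $F_\theta\to0$ uniformly as $y\to\infty$. Let $R\to\infty$, and then exhaust a countable dense set of phases, using the continuity of $\vec X_\theta(z)$ in $\theta$. With $K^*(x)=\sup_yK(x+\ii y)$ we obtain
\[
 \Bigl|\Bigl\{x\Bigm|K^*(x)\le s^2,\ \sup_{\theta,y}d(F_\theta(x+\ii y),0)>C\lambda s\Bigr\}\Bigr|\le C\ee^{-\lambda}\mathcal E/s^2 .
\]
Also $|\{K^*>s^2\}|\le C\mathcal E/s^2$. Finally,
\[
 |X_{21}|\le\sinh d(F_\theta,0),\qquad |X_{12}|\le\ee^{K/2}\sinh\bigl(d(F_\theta,0)+\tau_\theta\bigr),
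\]
and $X_{11}$, $X_{22}$ obey the same bounds with $\cosh$. Taking $\lambda=1$ and $s\le s_*=1$ gives the weak type inequality. Letting $\lambda\to\infty$ for each fixed $s$ gives boundedness almost everywhere.
\end{proof}

\subsection{The Fokas--Its--Kitaev problem}

Define the Cauchy transforms and the Weyl function
\[
 m(z)=\int\frac{\mu(\mathrm dt)}{t-z},\qquad c_k(z)=\int\frac{p_k(t)\ee^{-nV(t)}}{t-z}\mu(\mathrm dt),\qquad m_{n,V}=-\frac{c_n}{b_{n-1}c_{n-1}} .
\]
The function $m_{n,V}$ belongs to the Jacobi matrix with its first $n$ rows and columns removed \cite[Chapter~2]{Tes}. It is the Cauchy transform of a probability measure on the convex hull of $\Sigma$. We carry $d$ and $\delta$ to $\mathbb C^+$ by the Cayley transform.

Fix a compact interval $I$ in the interior of $\Sigma$ and an integer $N$. Let $\mathcal V=\mathcal V(I,N)$ be the class of $V$ whose degree and coefficients are bounded by $N$, with $\mathcal S(V)\le N$ and $\psi_V\ge1/N$ on $I$. We assume that it is not empty, so that $\log\rho\in L^1(I)$. Let $n_0$ be as in Lemma~\ref{l:trial}. Constants now depend on $\mu$, $\mathcal V$ and the point $x_0$ below, but not on $n$ or $V$.

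\begin{Proposition}\label{p:equi}
For almost every $x\in I$,
\[
 \lim_{y\to0}\ \sup_{n>n_0,\,V\in\mathcal V}\ \osc_{0<t\le y}m_{n,V}(x+\ii t)=0 .
\]
\end{Proposition}

\begin{proof}
Almost every interior point $x_0$ of $I$ has the following properties. The limit $\zeta_0=m(x_0+\ii0)$ lies in $\mathbb C^+$, and $x_0$ is a Lebesgue point of $m(\cdot+\ii0)$ for the metric $d$. We verify (H1)--(H3) in a small disk about such a point.

\emph{The phases.} By \eqref{eq:curve}, the coefficients of $P_V$ are bounded on $\mathcal V$. So $\psi_V$ continues analytically to a fixed disk about $x_0$, where $\Re\psi_V\ge1/(2N)$ and $|\psi_V|\le C$. The phase
\[
 \theta=\ii n(\mathfrak g_V-V/2)
\]
continues from the upper half-disk, is real on the axis, and has $\theta'=n\pi\psi_V$. Thus $\Im\theta\ge cny$ for $y\ge0$. For two pairs $(n,V)$ and $(\tilde n,\tilde V)$,
\[
 \theta'-\tilde\theta'=\frac{\tilde n^2P_{\tilde V}-n^2P_V}{\pi\,\Pi\,(n\psi_V+\tilde n\psi_{\tilde V})}.
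\]
The modulus of the denominator is comparable to $n+\tilde n$, so (H3) holds.

\emph{The matrices.} Up to normalization, the columns of the Fokas--Its--Kitaev matrix are
\[
 \vec p=\ee^{-nV/2}(-p_n,b_{n-1}p_{n-1})^{\mathsf T},\qquad \vec c=\ee^{nV/2}(-c_n,b_{n-1}c_{n-1})^{\mathsf T},\qquad \det[\vec p,\vec c]=1 .
\]
The matrix $\vec M=[\vec p,\ \vec c-m\vec p]$ is entire and real on the axis, and $\vec M(m,1)^{\mathsf T}=\vec c$. Put $\langle\vec u\rangle=\Im(u_1\overline{u_2})$. The substitution $\vec u\mapsto\frac12(u_1+\ii u_2,u_1-\ii u_2)^{\mathsf T}$ turns this form into $|u_1|^2-|u_2|^2$ and $\mathrm{SL}(2,\mathbb R)$ into $\mathrm{SU}(1,1)$. So we may check the hypotheses in the present coordinates.

\emph{Two crude bounds.} Let $h$ be the harmonic function in $\overline{\mathbb C}\setminus S_V$ with boundary values $\sum_{k=n-1}^n\log^+(p_k^2\ee^{-nV})$. Since $\int p_k^2\ee^{-nV}\rho\dd x\le1$, we have $h(\infty)\le2+2\mathcal S(V)$. The maximum principle gives
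\begin{equation}\label{eq:upper}
 |p_k|^2\le\ee^{2nG_V+h},\quad k=n-1,n,\qquad\text{and so}\qquad \|\ee^{\ii\theta}\vec p\|^2\le C\ee^h .
\end{equation}
The polynomial $Q$ of Lemma~\ref{l:trial} has bounded norm in $L^2(\ee^{-nV}\mu)$, so $\sum_{k<n}|p_k|^2\ge c|Q|^2$. By the Christoffel--Darboux formula,
\begin{equation}\label{eq:lower}
 -\langle\ee^{\ii\theta}\vec p\rangle=y\,\ee^{-2nG_V}\sum_{k<n}|p_k|^2\ge cy^C .
\end{equation}

\emph{The Weyl disk.} For $y>0$ we have
\begin{equation}\label{eq:disk}
 \langle\vec M(\zeta,1)^{\mathsf T}\rangle=\langle\vec p\rangle\bigl(|\zeta-\zeta_*|^2-r_*^2\bigr),\qquad r_*=\frac1{2|\langle\vec p\rangle|}\le Cy^{-C}\ee^{-cny},
\end{equation}
for some $\zeta_*=\zeta_*(z)$. The disk $\mathcal W(z)=\{|\zeta-\zeta_*|\le r_*\}$ contains $m(z)$. Its boundary is the closure of the set of points
\[
 \zeta^{(t)}(z)=m-\ee^{nV}\frac{c_n+tb_{n-1}c_{n-1}}{p_n+tb_{n-1}p_{n-1}},\qquad t\in\mathbb R .
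\]
Each $\zeta^{(t)}$ is meromorphic and real on the axis. Its poles $x_j$ are the nodes of a Gauss-type quadrature with positive weights, so its principal parts are positive multiples of $1/(x_j-z)$.

Hence $v=(-\Im\zeta^{(t)})^+$, extended by zero to $y\le0$, is continuous and subharmonic, and $v\le Cy^{-C}$. Lemma~\ref{l:domar}, applied to $(v-C')^+$ with $C'$ large, bounds $v$ by a constant in a smaller disk. Since $v$ vanishes on the axis, $v\le Cy$ in a still smaller one. So, near $x_0$, the point $\overline{\zeta_0}$ is at distance at least $\Im\zeta_0/2$ from $\mathcal W(z)$.

Let $\Phi$ be the outer function in $\mathbb C^+$ with $|\Phi|^2=\pi\rho$ on $I$ and $|\Phi|=1$ elsewhere. Set
\[
 \vec u^+=\Phi^{-1}(m,1)^{\mathsf T},\qquad \vec u^-=(\Im\zeta_0)^{-1/2}(\overline{\zeta_0},1)^{\mathsf T}.
\]
We have shown that $\pm\langle\vec M\vec u^\pm\rangle>0$ near $x_0$, which is (H1). The function $F$ corresponds to $m_{n,V}$. The function $\overline B$ corresponds to the conjugate of $m^-_{n,V}\in\mathbb C^-$, the ratio of the entries of $\vec M\vec u^-$.

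\emph{The majorant.} The functions $E^\pm=\log\bigl(\pm\langle\ee^{\mp\ii\theta}\vec M\vec u^\pm\rangle\bigr)$ are superharmonic, and $\det\vec M=1$ gives
\begin{equation}\label{eq:sum}
 E^++E^-+\delta\bigl(m_{n,V},\overline{m^-_{n,V}}\bigr)=K_0:=\log\frac{|m-\overline{\zeta_0}|^2}{4|\Phi|^2\Im\zeta_0}.
\end{equation}
By \eqref{eq:lower} and \eqref{eq:disk}, $E^-\ge C\log y-C$. Next, $\|\ee^{\ii\theta}\vec p\|\,\|\ee^{-\ii\theta}\vec c\|\ge1$ and
\[
 \langle\vec c\rangle/\|\vec c\|^2=\Im m_{n,V}/(1+|m_{n,V}|^2)\ge cy^3.
\]
So \eqref{eq:upper} gives $E^+\ge C\log y-C-h-\log|\Phi|^2$. The negative parts of $E^\pm$ therefore have bounded area integrals near $x_0$.

These negative parts also tend to zero at the axis. For $E^-$ this follows from continuity, since $-\langle\vec u^-\rangle=1$. For $E^+$, write
\[
 E^+=\log\Im m_{n,V}+\log|b_{n-1}c_{n-1}/\Phi|^2+\Re(nV-2\ii\theta).
\]
Up to a constant, $c_{n-1}$ is a product of Weyl functions, so it is outer. The boundary values of the first two terms add up to $-nV$ almost everywhere on $I$. As $z$ approaches an interior point of $I$, the second term differs by $o(1)$ from the Poisson integral of its values on $I$. By Jensen's inequality on $I$, the first term is at least the corresponding integral minus $o(1)$. So $\liminf E^+\ge0$.

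Extended by zero, the negative parts are thus subharmonic. They are bounded in a smaller disk, and so are at most $Cy$ in a still smaller one. Since $m-\overline{\zeta_0}$ and $\Phi$ are outer, \eqref{eq:sum} now gives (H2) with
\[
 K=\mathcal P\bigl[|K_0|\bigr]+Cy .
\]
On $I$, $K_0=\delta(m,\zeta_0)\le2d(m,\zeta_0)$. By the choice of $x_0$,
\begin{equation}\label{eq:small}
 K(x_0+\ii\varrho)\to0\qquad\text{as }\varrho\to0 .
\end{equation}

\emph{Conclusion.} By continuity we may replace $\mathcal V$ by a countable dense subset. Let $L(x)$ denote the limit in the statement. Apply Theorem~\ref{t:max} in the variable $(z-x_0)/\varrho$, with $\lambda=1$ and $s\le s_*=1$. The number $D$ depends only on $\mathcal V$, and
\[
 \varrho^{-1}|\{x\in[x_0,x_0+\varrho)\mid L(x)>C_Ds\}|\le C_DK(x_0+\ii\varrho)/s^2\to0 .
\]
So $\{L>C_Ds\}$ has right density zero at almost every point of $I$, and it is a null set. Let $s\to0$.
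\end{proof}

\section{Asymptotics of the recurrence coefficients and the polynomials}\label{s:rec}

\begin{proof}[Proof of Theorem~\ref{t:op}]
For each nonempty class $\mathcal V(I,N)$, where $I$ has rational endpoints, take the points of $I$ at which one of the following fails: Proposition~\ref{p:equi}, the properties required of $x_0$ in its proof, or the equality $\Im m(x+\ii0)=\pi\rho(x)$. Let $\mathcal N$ be the union of these null sets.

The domination principle gives $|G_{V_n}-G_V|\le\frac12\max_\Sigma|V_n-V|$, and hence $P_{V_n}\to P_V$. Let $x\notin\mathcal N$ be in the bulk of $V$. Then $P_V/\Pi<0$ near $x$. By \eqref{eq:curve}, for large $n$ all $V_n$ lie in one class $\mathcal V(I,N)$ with $x$ interior to $I$.

Write $m_n=m_{n,V_n}$ and $m_n^-=m^-_{n,V_n}$. Let $\tilde m_n=-p_{n-1}/(b_{n-1}p_n)$ be the Weyl function of the leading $n\times n$ block at its last site. Along the subsequence, $m_n\to m_+$ and $\tilde m_n\to m_-$ in $\mathbb C^+$, where $m_\pm$ are the Weyl functions of the two halves of $J^\circ$. Proposition~\ref{p:equi} allows us to interchange the limits $n\to\infty$ and $y\to0$. So the boundary values exist and
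\begin{equation}\label{eq:conv}
 m_n(x+\ii0)\to m_+(x+\ii0)\in\mathbb C^+ .
\end{equation}

We next identify $J^\circ$, using the preceding proof with $x_0=x$. The M\"obius map of $\vec M(z)$ takes the exterior of $\mathcal W(z)$ onto $\mathbb C^-$. It sends $\overline{\zeta_0}$ to $m_n^-$ and $\infty$ to $1/(b_{n-1}^2\tilde m_n)$. By \eqref{eq:disk} the radius of $\mathcal W(z)$ tends to zero, so the hyperbolic distance between these two images tends to zero.

By (H2), $1/(b_{n-1}^2\tilde m_n(z))$ therefore stays bounded, so $b^\circ_{-1}>0$. Moreover, for $z\in\mathbb C^+$ near $x$,
\[
 \delta\Bigl(m_+(z),\ 1\big/\bigl((b_{-1}^\circ)^2\,\overline{m_-(z)}\bigr)\Bigr)\le K(z).
\]
With \eqref{eq:small}, this gives $(b_{-1}^\circ)^2m_+\overline{m_-}=1$ at $x+\ii0$. This is the reflectionless condition, and it holds almost everywhere on $S_V$. Both $m_+$ and $m_-$ have non-real boundary values there. So neither is rational, all $b_k^\circ$ are positive, and the spectrum contains $S_V$.

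A compact subset of $\Sigma\setminus S_V^*$ stays away from $S_{V_n}$ for large $n$, and on it $2G_{V_n}-V_n\le-c$. By \eqref{eq:upper} and Harnack's inequality, the spectral measures $p_k^2\ee^{-nV_n}\mu$, $k=n-1,n$, tend to zero there. The sites $-1$ and $0$ are jointly cyclic for $J^\circ$, so its spectrum lies in $S_V^*$.

Finally, put
\[
 f_{n,k}=\frac{c_{n+k}(x+\ii0)}{\sqrt{\pi\rho(x)}\,\ee^{-nV_n(x)/2}} .
\]
The function $c_k-p_k\ee^{-nV_n}m$ is entire and real on the axis. Hence $\Im f_{n,k}$ is the left side of \eqref{eq:main}, and $b_{n-1}\Im(f_{n,-1}\overline{f_{n,0}})=1$. Also $f_{n,0}=-b_{n-1}m_n(x+\ii0)f_{n,-1}$. These two relations determine $(f_{n,-1},f_{n,0})$ up to a unimodular factor. By \eqref{eq:conv}, there are real $\varphi_n$ with $\ee^{-\ii\varphi_n}f_{n,k}\to f_k(x)$ for $k=-1,0$. The recurrence extends this to every fixed $k$, which proves \eqref{eq:main}.
\end{proof}

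\section{Conclusions and outlook}

Up to a phase, Szeg\H{o}'s condition is enough for the bulk asymptotics of the polynomials with varying weights to hold almost everywhere, for all polynomial fields at once. Theorem~\ref{t:op} gives no rate and does not identify $\varphi_n$. In view of \cite{Den1,Den2}, a formula for the phase should need an additional assumption on $\rho$, and it would be interesting to find the sharp one.

We have proved the inequality in Theorem~\ref{t:rh} only for $\lambda\le1$. Its optimal form for large $\lambda$ is left open, as is the dependence of the constant on $D$. The argument uses the polynomial form of $V$ through (H3) and Lemma~\ref{l:trial}. A natural next question, related to \cite[Problem~3]{Dei}, is whether the field can also be taken non-analytic.

\appendix

\section{A bound for subharmonic functions}

The following is a form of Domar's argument \cite{Dom}.

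\begin{Lemma}\label{l:domar}
There is an absolute constant $c>0$ with the following property. Let $v\ge0$ be continuous on a closed disk of radius $\ell$ and subharmonic inside. If
\[
 \iint_{\{v>0\}}(1+\log^+v)^{3/2}\le c\ell^2,
\]
then $v<1$ at the center.
\end{Lemma}

\begin{proof}
For $j\ge0$, let $S_j$ be the area of $\{\ee^{j-1}\le v<\ee^{j+1}\}$. By the Cauchy--Schwarz inequality, $\sum_j2\sqrt{S_j}<\ell$ if $c$ is small. Suppose that $v(z_j)\ge\ee^j$ and that $v<\ee^{j+1}$ on a disk of radius $t$ about $z_j$. The mean value inequality gives $\ee^j\le\ee^{j-1}+\ee^{j+1}S_j/(\pi t^2)$, so $t<2\sqrt{S_j}$. Hence there is a point $z_{j+1}$ within $2\sqrt{S_j}$ of $z_j$ with $v(z_{j+1})\ge\ee^{j+1}$. If $v\ge1$ at the center, this construction never leaves the disk, and $v$ is unbounded. That is impossible.
\end{proof}

\section{Construction of a trial polynomial}

We discretize the equilibrium measure at centers of mass, a method due to Totik \cite{Tot}.

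\begin{Lemma}\label{l:trial}
There are $n_0$, $C$ and $c$, depending only on $\Sigma$ and $N$, such that for $n>n_0$ and $V\in\mathcal V(I,N)$ there is a polynomial $Q$ of degree less than $n$ with
\[
 cy^C\ee^{nG_V(z)}\le|Q(z)|\le C\ee^{nG_V(z)}
\]
for $x$ in the convex hull of $\Sigma$ and $0\le y\le1$.
\end{Lemma}

\begin{proof}
Choose $n_0$ larger than the number of components of $S_V$, which is bounded by \eqref{eq:curve}. On a fixed bounded neighborhood of the convex hull of $\Sigma$, consider the measure
\[
 \varsigma=(n-n_0)\pi^{-1}|P_V/\Pi|^{1/2}\dd x .
\]
By Markov's inequality, $\int_J|P_V/\Pi|^{1/2}\asymp\max_J|P_V|^{1/2}\int_J|\Pi|^{-1/2}$ for every interval $J$. So $\varsigma$ is doubling, uniformly in $n$ and $V$. Consequently, for intervals $J\subset J'$,
\begin{equation}\label{eq:dbl}
 c(|J|/|J'|)^C\le\varsigma(J)/\varsigma(J')\le C(|J|/|J'|)^c .
\end{equation}

Cut each component of $S_V$ into cells $J$ of $\varsigma$-mass one and at most one remaining cell of smaller mass. Let $t_J$ be the center of mass of $J$, and put $Q(z)=\ee^{(n-n_0)\ell_V}\prod_J(z-t_J)$. Its degree is less than $n$. Set
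\[
 \epsilon_J(z)=\log|z-t_J|-\frac1{\varsigma(J)}\int_J\log|z-t|\,\varsigma(\mathrm dt).
\]
If $\dist(z,J)\ge|J|$, Taylor's formula gives $|\epsilon_J|\le C|J|^2/\dist(z,J)^2$. Otherwise $\log y-C\le\epsilon_J\le C$, where the upper bound uses \eqref{eq:dbl}.

We claim that $\sum_J|J|^2/(|J|+\dist(x,J))^2\le C$. The remaining cells are bounded in number, so consider those of mass one. Let $t_0$ be the smallest value of $|J|+\dist(x,J)$ among them. The cells for which this quantity lies in $[2^jt_0,2^{j+1}t_0)$ are contained in an interval of length comparable to $2^jt_0$, whose mass is at least $c2^{cj}$ by \eqref{eq:dbl}. By \eqref{eq:dbl} again, each occupies a fraction at most $C2^{-cj}$ of that interval. So together they contribute at most $C2^{-cj}$, and the claim follows.

In particular, only boundedly many cells have $\dist(z,J)<|J|$. Therefore
\[
 \log|Q|-(n-n_0)G_V=\sum_J\varsigma(J)\epsilon_J+\sum_J(1-\varsigma(J))\log|z-t_J|
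\]
lies between $C\log y-C$ and $C$. It remains to note that $G_V$ is bounded on bounded sets, uniformly on $\mathcal V(I,N)$.
\end{proof}

\end{document}
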